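\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cl}{\operatorname{cl}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Property}[theo]{Property}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}

\title{Stable laminations which extend to no foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The local stable manifolds of a basic set form a lamination. On every manifold of dimension at least $6$, we construct a basic set whose stable lamination is contained in no foliation of a neighborhood, not even a topological, non-invariant one. The property survives $C^1$ perturbations. On the other hand, an invariant extension exists when the lamination has codimension one, or when the stable slices of the basic set have topological dimension at most one. This covers all basic sets in dimension $3$. Finally, we construct a structurally stable diffeomorphism whose stable laminations have no compatible tubular neighborhoods. This answers negatively the existence problem for trellis structures left open by Berger.
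\end{abstract}

\section*{}

By the stable manifold theorem, the local stable manifolds of a basic set fit together into a lamination. Here a \emph{basic set} of a $C^1$ diffeomorphism $f$ of a manifold $M$ is a compact, invariant, hyperbolic set $\Lambda$ which is transitive and locally maximal. We denote by $s$ and $u$ its stable and unstable dimensions, and by $W^s_\epsilon(z)$ and $W^u_\epsilon(z)$ the local invariant manifolds of $z\in\Lambda$. The sets $\Lambda\cap W^s_\epsilon(z)$ are its \emph{stable slices}.

Unless $\Lambda$ is an attractor, the lamination does not fill a neighborhood of $\Lambda$. We study whether the missing leaves can be supplied.

\begin{defi}
A \emph{foliation} is given by an atlas of homeomorphisms onto $\R^s\times\R^u$ whose changes of coordinates are locally of the form $(a,b)\mapsto(\phi(a,b),\psi(b))$. A foliation of a neighborhood of $\Lambda$ \emph{extends the stable lamination} if, for some $\epsilon>0$, every $W^s_\epsilon(z)$ with $z\in\Lambda$ lies in a leaf. It is a \emph{stable foliation} of $\Lambda$ if, in addition, its leaves are $C^1$, their tangent field is continuous, and $f$ sends small plaques close to $\Lambda$ into plaques.
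\end{defi}

Stable foliations were the tool of the first proofs of structural stability. Palis \cite{Pa} and Palis--Smale \cite{PS} built them, under the name of tubular families, around periodic orbits. De Melo \cite{dM} built them around the basic sets of surfaces, where they later became a basic ingredient of the theory of homoclinic bifurcations \cite{PT}. Pixton \cite{Pi} extended the invariant laminations of zero-dimensional basic sets in any dimension. For a general basic set, Hirsch, Palis, Pugh and Shub \cite{HPPS} obtained in 1970 a substitute: semi-invariant families of disks, which are allowed to overlap. Robinson's proof of structural stability \cite{Rs} relies on families of that kind.

Genuine foliations are needed again in Berger's persistence theory \cite{Be2}, where they are called tubular neighborhoods. He constructs them on surfaces in \cite[\S1.3]{Be1}, and records there that their existence is open in higher dimension. To our knowledge, no basic set without a stable foliation was known. We show that such sets exist, and that the obstruction involves neither invariance nor smoothness.

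\begin{theo}[Main result]\label{main}
Every manifold of dimension $n\ge 6$ supports a $C^\infty$ diffeomorphism $f$ with a basic set $\Lambda$ such that no foliation extends the stable lamination of $\Lambda$. The same holds for the continuation of $\Lambda$ for every diffeomorphism $C^1$ close to $f$.
\end{theo}

Here is the mechanism. Inside an unstable manifold, $\Lambda$ contains a $2$-sphere enclosing two other points of $\Lambda$. This configuration slides along the stable manifolds over a second $2$-sphere, and meanwhile one of the two points travels all around the other. A foliation would trivialize the family, which is impossible. Backward iteration brings the whole picture as close to $\Lambda$ as we wish.

The example needs stable slices of dimension two, and codimension greater than one:

\begin{theo}\label{positive}
Let $\Lambda$ be a basic set of a $C^1$ diffeomorphism. If $u\le 1$, or if the stable slices of $\Lambda$ have topological dimension at most $1$, then $\Lambda$ has a stable foliation.
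\end{theo}

The bound on the slices is optimal (Remark \ref{sharp}). A slice of dimension $s$ has non-empty interior in its stable manifold \cite{HW}, and this forces $\Lambda$ to be a repeller \cite[Lemma 4.9]{Bo}. Hence:

\begin{coro}
In dimension at most $3$, every basic set has a stable foliation. In dimension $4$, this holds for every basic set except possibly the repellers with $s=u=2$.
\end{coro}

A second problem arises when there are several basic sets. A diffeomorphism is $AS$ if it satisfies Axiom A and the strong transversality condition. The stable sets of its basic sets are then laminations which stratify the manifold. A \emph{trellis structure} \cite{Be1,Be2} extends each stratum $X$ to a foliation $\mathcal L_X$ of a neighborhood, with $C^1$ leaves and continuous tangent field. Among other conditions, the leaves of every stratum which accumulates on $X$ must be foliated, close to $X$, by plaques of $\mathcal L_X$. Every $AS$ surface diffeomorphism has such a structure \cite{dM,Be1}. This fails in higher dimension:

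\begin{theo}\label{trellis}
There is an $AS$ diffeomorphism $f$ of $\T^4\times\mathbb S^4$ such that no diffeomorphism $C^1$ close to $f$ admits a trellis structure, invariant or not, on its stratification by stable sets.
\end{theo}

These results leave two cases undecided.

\begin{ques}
Does every basic set in dimension $5$ have a stable foliation? Does every repeller with $s=u=2$ have one?
\end{ques}

Theorem \ref{positive} is proved in Section \ref{sec1}. Section \ref{sec2} describes two obstructions, the second of which gives Theorem \ref{trellis}. Section \ref{sec3} realizes the first one in a basic set.

\section{Geometry and dynamics close to a basic set}\label{sec1}

We fix a basic set $\Lambda$ with $u\ge1$, the case of a sink being trivial, and an adapted metric with constant $\lambda<1$. The subscript $\loc$ refers to invariant manifolds of a fixed small size. Recall that $\Lambda$ has a local product structure, and that a forward (resp.\ backward) orbit which stays close to $\Lambda$ lies in $W^s_\loc(\Lambda)$ (resp.\ $W^u_\loc(\Lambda)$); see \cite{HPPS}.

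\subsection{The space of orbits}

Following \cite{Pa,HPPS,dM}, we reduce the problem to a fundamental domain. Let $W$ be the closure of $W^u_\epsilon(\Lambda)$, with $\epsilon$ very small. By the local product structure, $f^{-1}(W)$ lies in the interior of $W$ relative to $W^u_\loc(\Lambda)$. Thus $\Delta:=\cl(W\setminus f^{-1}(W))$ is disjoint from $f^{-2}(W)$. We choose small open sets $N\supset W$ and $O\supset \Delta$, with $O\subset N$, such that
\begin{equation}\label{exit}
f^2(\cl O)\cap \cl N=\emptyset .
\end{equation}

Let us identify $z$ with $f(z)$ whenever both points are in $O$. The quotient of $O$ is a $C^1$ manifold, possibly non-Hausdorff. The image $Q$ of $\Delta$ is compact, and any two of its points have disjoint neighborhoods. So $Q$ has a Hausdorff neighborhood $\mathcal V$. As $O$ is small, $Q$ is also the image of $O\cap W^u_\loc(\Lambda)$. It is therefore a compact lamination with $u$-dimensional leaves, namely the space of orbits of $W^u(\Lambda)\setminus\Lambda$. A \emph{transverse foliation} will be a $C^1$ foliation of dimension $s$ of an open subset of $\mathcal V$, transverse to the leaves of $Q$.

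\begin{prop}\label{reduction}
If a neighborhood of $Q$ carries a transverse foliation, then $\Lambda$ has a stable foliation.
\end{prop}

\begin{proof}
After shrinking $O$, we get a $C^1$ foliation $\mathcal G$ of a neighborhood of $\cl O$, transverse to the plaques of $W^u_\loc(\Lambda)$, with $f^*\mathcal G=\mathcal G$ on $O\cap f^{-1}(O)$. Call $n\ge0$ \emph{admissible} for $z$ if $z,\dots,f^n(z)\in N$ and $f^n(z)\in O$. By \eqref{exit}, two admissible times differ by at most one, and a forward orbit contained in $N$ avoids $\cl O$.

Every $z$ close to $\Lambda$ whose orbit leaves $N$ has an admissible time. Indeed, let $z_k\to\Lambda$ leave $N$ for the first time at $m_k+1$. A limit point of $f^{m_k}(z_k)$ has its backward orbit in $\cl N$ and is not in $f^{-1}(W)$. So this backward orbit meets $\Delta$, which gives an admissible time for infinitely many $z_k$.

Thus a small neighborhood $U$ of $\Lambda$, disjoint from $O$, splits into the open set $U_1$ of points with an admissible time, and the set $U_0\subset W^s_\loc(\Lambda)$ of points which stay in $N$. On $U_1$, the foliations $(f^n)^*\mathcal G$ with $n$ admissible define a $C^1$ foliation. Let $E$ be the plane field tangent to it on $U_1$, and to the stable manifolds on $U_0$. It is invariant on $U\cap f^{-1}(U)$.

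The field $E$ is continuous. Otherwise there are $z_k\in U_1$ tending to $z\in U_0$, and unit vectors $v_k\in E(z_k)$ tending to $v\notin E(z)$. Some iterate of $v$ lies in the interior of an invariant unstable cone field on $\cl N$. The admissible times $n_k$ tend to infinity. So the directions of $Tf^{n_k}(v_k)$ accumulate on a direction tangent to an unstable plaque at a point of $\cl O$. This direction is also tangent to $\mathcal G$, a contradiction.

Consequently $Tf$ contracts $E$ close to $\Lambda$. If a short curve tangent to $E$ passes through a point $z\in U_0$ close to $\Lambda$, its iterates remain in $U$ and shrink, so it lies in the stable manifold of $z$. Hence every point close to $\Lambda$ lies on an integral manifold of $E$, which locally contains all curves tangent to $E$ through this point. In coordinates where $E$ is a field of graphs over $\R^s$, the lifts of radial segments tangent to $E$ are then unique. So they depend continuously on the initial point, and provide foliation charts.
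\end{proof}

A \emph{box} is a subset $B$ of $Q$ which, in a chart $\R^u\times\R^s$ of $\mathcal V$ with first coordinate $x$, is a disjoint union of graphs $P_t=\{(x,\gamma_t(x)):\|x\|\le1\}$, $t\in T$. Here $T$ is a compact subset of a slice $\Lambda\cap W^s_\loc(a)$, and $P_t$ lifts into $W^u_\loc(t)$. The maps $\gamma_t$ extend to a larger ball and depend continuously on $t$ in the $C^1$ topology. The set $Q$ is a finite union of boxes.

The projection $B\to T$ is only continuous, but the dynamics smooths it:

\begin{lemm}\label{smoothing}
There are $C^1$ maps $r_n$, from neighborhoods of $B$ to $W^s(a)$, such that $r_n|P_t$ converges to the constant $t$ in the $C^1$ topology, uniformly in $t\in T$.
\end{lemm}

\begin{proof}
Fix a smooth plane field close to $E^u$ near $\Lambda$. Its exponential defines, around each point $f^{-n}(t)$, a $C^1$ retraction $q_n$ onto a local piece of $f^{-n}(W^s(a))$. The size of its domain and the norm of its derivative are uniform. For $n$ large the domain contains $f^{-n}(P_t)$, and the retractions attached to nearby values of $t$ agree. So $r_n:=f^n\circ q_n\circ f^{-n}$ is well defined near $B$. On $P_t$, both its distance to $t$ and its derivative are $O(\lambda^{2n})$.
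\end{proof}

\subsection{The case of one dimensional slices}

\begin{prop}\label{dimone}
If the stable slices have dimension at most $1$, then a neighborhood of $Q$ carries a transverse foliation.
\end{prop}

As in Thurston's construction of foliations near a skeleton \cite{Th}, the point is that we never have to interpolate between more than two foliations.

\begin{proof}
Let $\mathcal G$ be a transverse foliation near a compact, possibly empty, set $C\subset Q$, and let $B$ be a box. By induction on the number of boxes, it is enough to find a transverse foliation near $B$ which equals $\mathcal G$ near $C\cap B$.

Let $\chi$ be a $C^1$ function equal to $1$ near $C\cap B$ and supported in a small neighborhood of this set. Let $\psi_t$ be the map which slides a point along its $\mathcal G$-plaque to the extended graph $P_t$ and returns the coordinate $x$. Put
\[\phi_t:=\chi\psi_t+(1-\chi)x,\qquad \kappa_{tt'}(x):=\phi_t(x,\gamma_{t'}(x)).\]
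The maps $\phi_t$ are defined on neighborhoods of $P_t$ of uniform size, have equicontinuous derivatives, and equal $x$ on $P_t$. So $\kappa_{tt'}$ tends to the identity in the $C^1$ topology as $d(t,t')\to0$, uniformly. Near the points of $C\cap B$ which are close enough to both $P_t$ and $P_{t'}$, the map $\phi_t$ defines $\mathcal G$ and
\begin{equation}\label{compat}
\phi_t=\kappa_{tt'}\circ\phi_{t'}.
\end{equation}

As $\dim T\le1$, we can cover $T$ by finitely many open sets $T_\alpha\subset W^s(a)$, as small as we wish, no three of which meet. Pick $t_\alpha\in T\cap T_\alpha$, and write $\phi_\alpha$, $\kappa_{\alpha\beta}$ for the corresponding maps. Let $(\rho_\alpha)$ be a subordinate $C^1$ partition of unity near $T$, and put $\hat\rho_\alpha:=\rho_\alpha\circ r_n$. We consider the maps
\[\begin{array}{ll}
\phi_\alpha&\text{on the interior of }\{\hat\rho_\alpha=1\},\\[2pt]
\hat\rho_\alpha\phi_\alpha+\hat\rho_\beta\,\kappa_{\alpha\beta}\circ\phi_\beta\quad&\text{on }r_n^{-1}(T_\alpha\cap T_\beta),\text{ for }\alpha<\beta.
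\end{array}\]
Their domains cover $B$. Take first the $T_\alpha$ small and then $n$ large. By Lemma \ref{smoothing}, all these maps are $C^1$ close to $x$ along the plaques of $B$. So they are submersions near $B$, with fibers transverse to the plaques.

Two domains of the same type are disjoint. Where a domain of the second type meets one of the first type, the second map equals $\phi_\alpha$ or $\kappa_{\alpha\beta}\circ\phi_\beta$, and so has the same fibers as the first. Thus we have defined a transverse foliation. By \eqref{compat} it equals $\mathcal G$ near $C\cap B$.
\end{proof}

\subsection{The case of codimension one}

\begin{prop}\label{codimone}
If $u=1$, then a neighborhood of $Q$ carries a transverse foliation.
\end{prop}

\begin{proof}
Give $W^u(\Lambda)=\bigcup_k f^k(W)$ the inductive limit topology, so that $W^u(\Lambda)\setminus\Lambda$ is an infinite cyclic covering of $Q$. Its leaves are the \emph{gaps}, that is, the components of the sets $W^u(z)\setminus\Lambda$, $z\in\Lambda$. With a partition of unity on $Q$, we construct a continuous metric along the gaps which $f$ multiplies by $2$.

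In a gap, the points of $\Delta$ are within bounded Riemannian distance of an endpoint. So they form a set whose new length is uniformly bounded. By invariance, the part of any gap lying in $f^{-k}(W)$ has length $O(2^{-k})$. On the other hand, a half-leaf which misses $\Lambda$ eventually stays outside $W$. There the new metric is bounded below by a metric lifted from the compact lamination $Q$, so this half-leaf has infinite length.

Orient the gaps locally, and let $\ell_+,\ell_-\in(0,\infty]$ be the distances to the forward and backward ends. By the local product structure, a finite endpoint depends continuously on the gap. With the two estimates above, this shows that $1/\ell_+$ and $1/\ell_-$ are continuous. Every gap has at least one finite end. Thus
\[\zeta:=1/\ell_+-1/\ell_-\]
is continuous, and has the continuous positive derivative $\ell_+^{-2}+\ell_-^{-2}$ along the gaps. It changes sign with the orientation and is divided by $2$ by $f$. So it defines a section of a flat line bundle over $Q$, with transition functions $\pm2^k$. This bundle extends to a neighborhood of $Q$.

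In a box, take a fine partition of unity $(\rho_\alpha)$ near $T$ and then $n$ large. By Lemma \ref{smoothing}, the $C^1$ function $\sum_\alpha(\rho_\alpha\circ r_n)\,\zeta(x,\gamma_{t_\alpha}(x))$ approximates $\zeta$ together with its derivative along the plaques. Patching these approximations, we get a $C^1$ section near $Q$ whose derivative along the leaves does not vanish. Its level sets in flat trivializations form a transverse foliation.
\end{proof}

Theorem \ref{positive} follows from Propositions \ref{reduction}, \ref{dimone} and \ref{codimone}.

\section{Obstructions to the existence of tubular neighborhoods}\label{sec2}

Both obstructions rest on a classical fact: a flat bundle over a simply connected base is trivial.

\subsection{Twisted cubes}

Let $|\cdot|$ be the maximum norm on $\R^3$. Put $D:=[-1,1]^3$ and $S:=\partial D$, and fix a point $\sigma\in S$.

\begin{defi}\label{twisted}
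Let $\Lambda$ be a basic set with $u=3$. A \emph{twisted cube} for $\Lambda$ is a continuous map $c:D\times S\to M$ such that:
\begin{itemize}
\item[$(i)$] each $c(\cdot,y)$ is injective, and the diameter of $f^{-n}(c(D\times\{y\}))$ tends to $0$ as $n\to+\infty$, uniformly in $y$;
\item[$(ii)$] each of the maps $y\mapsto c(x,y)$ with $x\in S\cup\{0\}$, as well as the map $y\mapsto c(y/2,y)$, takes its values in $\Lambda$ and is continuous into a single stable manifold, with its leaf topology.
\end{itemize}
\end{defi}

\begin{prop}\label{obstruction}
If $\Lambda$ has a twisted cube, then no foliation extends its stable lamination.
\end{prop}

\begin{proof}
Suppose that such a foliation exists. We may assume that $W^s_\epsilon(z)\cap W^u_\epsilon(z)=\{z\}$ for $z\in\Lambda$. By invariance of domain, the open disk $W^s_\epsilon(z)$ is open in its leaf. The boundary of $W^s_{\epsilon/2}(z)$ is at a uniform distance from $z$. So every plaque through $z$ of small enough diameter is contained in $W^s_\epsilon(z)$.

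Choose finitely many foliation charts $U_\alpha$ of small diameter, with projections $\pi_\alpha:U_\alpha\to\R^3$ whose fibers are the plaques, and open sets $V_\alpha\Subset U_\alpha$ which cover $\Lambda$. By compactness, there is $\epsilon'>0$ such that, for $z\in V_\alpha\cap V_\beta$, the ball $B(z,\epsilon')$ lies in $U_\alpha\cap U_\beta$, and $\pi_\alpha$ and $\pi_\beta$ have the same fibers in this ball.

We replace $c$ by $f^{-n}\circ c$ with $n$ large. Then each cube $c(D\times\{y\})$ has diameter less than $\epsilon'/2$, and lies in $W^u_\epsilon(z)$ for each of its points $z\in\Lambda$. When $c(0,y)\in V_\alpha$, put
\[g^\alpha_y:=\pi_\alpha\circ c(\cdot,y):D\to\R^3,\qquad \Omega^\alpha_y:=g^\alpha_y(D).\]
These maps have three properties.
\begin{itemize}
\item[(a)] \emph{A point $x\in S\cup\{0\}$ is the only preimage of $g^\alpha_y(x)$.} Indeed, the plaque of $z=c(x,y)$ lies in $W^s_\epsilon(z)$, whereas the cube lies in $W^u_\epsilon(z)$.
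\item[(b)] \emph{The points $g^\alpha_y(x)$, for $x\in S\cup\{0\}$, and $g^\alpha_y(y/2)$ are locally constant in $y$.} This follows from $(ii)$.
\item[(c)] \emph{The set $\Omega^\alpha_y$ is the union of the sphere $g^\alpha_y(S)$ and of the bounded component of its complement.} Indeed, by the Jordan--Brouwer theorem, the embedding $g^\alpha_y|S$ has degree $\pm1$ around the points of this component, so they all belong to $\Omega^\alpha_y$. By (a), the connected set $g^\alpha_y(\inte D)$ misses the sphere, so it equals this component.
\end{itemize}
By (b) and (c), $\Omega^\alpha_y$ is locally constant in $y$.

When both are defined, $g^\alpha_y$ and $g^\beta_y$ have the same fibers. Thus $g^\beta_y=\kappa^{\beta\alpha}_y\circ g^\alpha_y$ for a unique homeomorphism $\kappa^{\beta\alpha}_y:\Omega^\alpha_y\to\Omega^\beta_y$. It is locally constant in $y$, because the cubes of nearby parameters lie in a common ball where $\pi_\alpha$ and $\pi_\beta$ have the same fibers. These homeomorphisms form a cocycle.

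Fix $y_0\in S$ and an index $\alpha_0$ with $c(0,y_0)\in V_{\alpha_0}$. As $S$ is simply connected, there are homeomorphisms $\kappa^\alpha_y:\Omega^\alpha_y\to\Omega^{\alpha_0}_{y_0}$, locally constant in $y$, with $\kappa^\beta_y\circ\kappa^{\beta\alpha}_y=\kappa^\alpha_y$ and $\kappa^{\alpha_0}_{y_0}=\mathrm{id}$. Hence
\[G(x,y):=\kappa^\alpha_y\circ g^\alpha_y(x)\]
defines a continuous map $D\times S\to\R^3$. By (b), $G(0,y)$ is constant, and we may assume that it is $0$. By (a), $G$ sends $(D\setminus\{0\})\times S$ into $\R^3\setminus\{0\}$.

In the second homology group of $(D\setminus\{0\})\times S$, the class of $y\mapsto(y/2,y)$ is the sum of the classes of $y\mapsto(\sigma,y)$ and of $x\in S\mapsto(x,y_0)$. By (b), $G$ is constant on the first two spheres. So $G(\cdot,y_0)|S$ has degree $0$ around the origin. By (c), this degree is $\pm1$, a contradiction.
\end{proof}

\subsection{A Hopf fibration between two strata}

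We now prove Theorem \ref{trellis}.

\paragraph{Construction.}
Let $L$ be an even power of the companion matrix of the Pisot polynomial $t^4-t^3-1$. It is an Anosov automorphism of $\T^4$ with $\dim E^s=3$, and $L|E^s=e^B$ for some real matrix $B$. By the isotopy theorem of Smale and Shub--Sullivan \cite{Sm,SS}, $L$ is isotopic to an $AS$ diffeomorphism $h$ with zero-dimensional nonwandering set. A repeller of $h$ is then a periodic source. Passing to a power, we may assume that $h$ has a fixed source $q$.

Choose a Euclidean sphere $\mathbb S^2\subset E^s$ such that $(t,\omega)\mapsto e^{tB}\omega$ is a diffeomorphism from $\R\times\mathbb S^2$ onto $E^s\setminus\{0\}$. Let $H:\mathbb S^3\to\mathbb S^2$ be the Hopf fibration. Take a smooth path $(\Phi_t)_{t\in[0,1]}$ of diffeomorphisms of $\T^4$, equal to the identity near $0$ and to $Lh^{-1}$ near $1$. Extend it to $t\in\R$ by $\Phi_{t+1}=L\Phi_th^{-1}$. For $y=2^t\theta\in\R^4\setminus\{0\}$, with $\theta\in\mathbb S^3$, put
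\[\Psi_y(x):=\Phi_t(x)+k\,e^{tB}H(\theta),\]
where $k$ is a large constant. Then $\Psi_{2y}\circ h=L\circ\Psi_y$. Moreover:
\begin{itemize}
\item[$(\star)$] for every $x\in\T^4$, the $E^s$-component of the derivative of the map $(t,\omega)\mapsto\Phi_t(x)+k\,e^{tB}\omega$ is everywhere invertible.
\end{itemize}
For $t\in[0,1]$ this holds by compactness when $k$ is large, and for the other $t$ by equivariance.

Write $\mathbb S^4=\R^4\cup\{\infty\}$. We glue $M_\infty:=\T^4\times(\mathbb S^4\setminus\{0\})$ to $M_0:=\T^4\times\R^4$ by $(x,y)\mapsto(\Psi_y(x),y)$. Letting $k$ decrease to $0$ deforms the family $(\Psi_\theta)_{\theta\in\mathbb S^3}$ to the identity, so the resulting manifold is $\T^4\times\mathbb S^4$. The maps $(Lx,2y)$ on $M_0$ and $(h(x),2y)$ on $M_\infty$ define a diffeomorphism $f$.

\paragraph{Proof that $f$ is $AS$.}
The nonwandering set is the union of the repeller $X:=\T^4\times\{0\}$ and of $\Omega(h)\times\{\infty\}$, so $f$ satisfies Axiom A. Strong transversality holds along the two invariant tori because it holds for $L$ and $h$. Any other point lies on an unstable leaf of $X$, which is tangent to $E^u\times\R^4$ in $M_0$. The stable manifold through this point contains a graph $\{(\Psi_y(x),y):y\ne0\}$, and this graph is transverse to the unstable leaves by $(\star)$.

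\paragraph{Proof that there is no trellis.}
The repeller $X$ is a stratum. Let $Y$ be the stable manifold of $(q,\infty)$ with this point removed, that is, the graph of $y\mapsto\Psi_y(q)$. It is parametrized by $(t,\theta)\in\R\times\mathbb S^3$, and it approaches $X$ as $t\to-\infty$. Consider the circle bundle
\[\varpi:Y\to\R\times\mathbb S^2,\qquad (t,\theta)\mapsto(t,H(\theta)).\]
By $(\star)$, the projection of $Y$ to a local leaf space of the unstable foliation of $X$ is the composition of $\varpi$ with a local homeomorphism. This is a topological property. As $f$ is structurally stable \cite{Rs}, it also holds for every diffeomorphism $C^1$ close to $f$, once $X$, $Y$ and $\varpi$ are transported by the conjugacy.

Suppose that such a diffeomorphism has a trellis. The foliation $\mathcal L_X$ is tangent to $E^s$ along $X$, so it is transverse to the unstable foliation near $X$. Moreover $Y$ is saturated by $\mathcal L_X$ near $X$. So for $t_0$ very negative, $\mathcal L_X$ induces on $\varpi^{-1}\big((-\infty,t_0)\times\mathbb S^2\big)$ a foliation which forms a local product with the fibers of $\varpi$. The fibers are compact. By Ehresmann's path lifting argument, each leaf is a covering of the simply connected base $(-\infty,t_0)\times\mathbb S^2$. This gives a section of the Hopf fibration, a contradiction. \qed

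\section{Proof of main Theorem \ref{main}}\label{sec3}

We construct a basic set with a twisted cube in $\R^6$. The first step gives a hyperbolic set whose stable set meets a horizontal disk along a sphere. The second step connects it to its time-reversed copy by three tubes, one of which is twisted. The third step closes up the picture into a basic set.

We use several times the \emph{disk theorem} \cite[Ch.~8]{Hi}: in a connected oriented manifold, two finite families of disjoint, equally oriented embeddings of a cube of full dimension differ by a compactly supported diffeomorphism.

\subsection{A planar model}

We start from the construction of the Plykin attractor (\cite{Pl}, \cite[\S17.2]{KH}). Take a hyperbolic matrix in $SL_2(\Z)$, congruent to the identity modulo $2$, with eigenvalues $\mu>1>1/\mu>0$. Use eigencoordinates $(x,y)$, the \emph{vertical} direction $y$ being stable. A derived-from-Anosov surgery at the four half-integer points gives an orientation preserving $C^\infty$ diffeomorphism $h_0$ of $\T^2$ with the following properties.
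\begin{itemize}
\item It commutes with $-\mathrm{id}$, preserves the vertical foliation, and multiplies $dx$ by $\mu$.
\item The four points are sources, and $h_0(x,y)=(\mu x,\nu y)$ near the origin, with $\nu>1$.
\item The complement of the unstable sets of the sources is a mixing, one dimensional hyperbolic attractor $A$. Its stable direction is vertical and its stable slices are zero-dimensional. It attracts every point but the sources.
\end{itemize}

Fix a primitive integer vector $m$ with two positive eigencoordinates, then a very small square $R:=[-r,r]^2$. Inside $R$ we change $h_0$ into a diffeomorphism $h(x,y)=(\mu x,h_2(x,y))$ which still commutes with $-\mathrm{id}$ and satisfies $h_2(x,0)=0$. We ask that
\[h(x,y)=\Big(\mu x,\ y_1+\frac{y-y_1}2\Big)\quad\text{on}\quad R_p:=\{|x|\le\rho,\ |y-y_1|\le\rho\},\]
where $y_1:=r/2$ and $0<\rho<r/(4\mu)$. Thus $p:=(0,y_1)$ is a saddle.

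Let $R_0:=\{0\}\times[-r,r]$. The sets $R$, $R_0$ and $R\cap\{xy<0\}$ are all mapped into themselves by $h^{-1}$. Every point outside $R_0$ and the three other sources converges to $A$. The backward orbit of a point outside $A$ accumulates only on $R_0$ or on these sources.

From now on we work in the sphere $\T^2/\pm\mathrm{id}$, with the same notations. Let $\gamma$ be the right unstable separatrix of $p$, and put
\[\Gamma:=A\cup\{p\}\cup\gamma .\]
This set is compact. It is hyperbolic with vertical stable direction, since $|dx|$ is expanded and every forward orbit in $\Gamma$ converges to $A$ or to $p$.

Let $J$ be the projection of the straight segment from $(0,y_1+a)$ to $m+(0,-y_1+b)$, with $a,b\in(0,\rho)$. For generic $a$ and $b$, this segment has irrational slope in the standard coordinates and contains no half-integer point. Then $J$ is an embedded arc, transverse to the vertical foliation. It meets $R_0$ only at its endpoints
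\[m_+=(0,y_1+a),\qquad m_-=(0,y_1-b),\]
which lie on two different orbits of $W^s(p)$. As $r$ is small and $m$ is in the positive quadrant, $J$ misses $R\cap\{xy<0\}$, and near its endpoints it lies in $R_p\cap\{x\ge0\}$. By the lambda lemma, the arcs $h^n(J)$ accumulate only on $\Gamma$.

Let $R_-:=\{-\mu\rho\le x\le-\rho,\ |y-y_1|\le\rho\}$. Every point of $R_p\cap\{x<0\}$ has a forward iterate in $R_-$. Choose a point $w$ in the interior of $R_-$ with $y=y_1$; it lies on the left separatrix of $p$. The compact set
\[Z_1:=\Gamma\cup\bigcup_{n\ge0}h^n(J)\cup\{h^{-n}(w):n\ge1\}\]
misses $R_-$ and the branch points, and meets $R_0$ only in the interior of $R_p$. We fix a compact neighborhood $V$ of $Z_1$ with the same three properties.

Finally we thicken and slightly prolong $J$ into an embedding $j$ of $[-3,3]^2$. We ask that $j([-1,1]\times\{0\})=J$, that $j$ sends vertical segments to vertical segments, and that $j(x,0)\in R_p\cap\{x<0\}$ for $|x|>1$.

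\begin{Property}\label{planar}
If $j$ is thin enough, then:
\begin{itemize}
\item[(a)] The orbit of $j(x,0)$ converges to $A$ if $|x|<1$, converges to $p$ if $|x|=1$, and leaves $V$ if $|x|>1$.
\item[(b)] A backward orbit contained in $V$ lies in $A\cup W^u(p)$. A full orbit contained in $V$ lies in $\Gamma$.
\item[(c)] The image of $j$ misses the compact set formed by $p$, the points $h^n(m_\pm)$ with $n\ge1$, and the points $h^{-n}(w)$ with $n\ge0$.
\end{itemize}
\end{Property}

\begin{proof}
Item (a) follows from the construction. So does (c), since $J$ misses this compact set. If a backward orbit in $V$ is not in $A$, its limit set is an invariant subset of $V\cap R_0\subset R_p$, hence equals $\{p\}$. Every orbit of the left separatrix meets $R_-$. This proves (b).
\end{proof}

All the sets we use stay away from the four branch points. We delete one of them and smooth $h$ near the others. This allows us to regard $h$ as an orientation preserving $C^\infty$ diffeomorphism of $\R^2$.

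\subsection{First step: a hyperbolic set which attracts a sphere}

Let $F:=h\times h\times h$, acting on $\R^6=(\R^2)^3$. It preserves the product of the vertical foliations, which we still call vertical. Put
\[X:=\{z\in\Gamma^3:\ z_i=p\text{ for some }i\}.\]
This is a hyperbolic set with $s=u=3$. For $i=1,2,3$, let $X_i\subset X$ be defined by $z_i=p$ and $z_k\in A$ for $k\neq i$. It is transitive since $A$ is mixing. Let $z^i$ be a point whose $i$-th coordinate is $w$ and whose other coordinates are in $A$.

Let $K:=3D\times3D$, with coordinates $(x,y)\in\R^3\times\R^3$. The \emph{entrance chart} is
\[e:K\to\R^6,\qquad e(x,y):=\big(j(x_1,y_1),\,j(x_2,y_2),\,j(x_3,y_3)\big).\]
The set
\[Z:=X\cup\bigcup_{n\ge0}F^n\big(e(S\times\{0\})\big)\cup\{F^{-n}(z^i):\ n\ge1,\ i=1,2,3\}\]
is a compact subset of $Z_1^3$, disjoint from $A^3$ and from the points $z^i$. It is a countable union of compact sets of dimension at most $2$, so it has dimension at most $2$. Every point of $F(Z)$ has a coordinate in the set of Property \ref{planar}(c). Thus
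\[e(K)\cap F(Z)=\emptyset .\]
We choose three \emph{exit charts} $o_i:K\to\R^6$, with small images disjoint from each other and from $Z$. We ask that $o_i(0,0)=z^i$ and that $o_i(\{0\}\times3D)$ is a product of three vertical segments.

\paragraph{The mirror copy.}
Let $\tau$ be the reflection in a hyperplane far from all these sets. Put
\[F':=\tau F^{-1}\tau,\quad Z':=\tau F(Z),\quad e'(x,y):=\tau e(y,x),\quad o_i'(x,y):=\tau o_i(y,x).\]
Both $\tau$ and the exchange of $x$ and $y$ reverse orientation. So $e'$ has the orientation of $e$, and $o'_i$ that of $o_i$.

By the disk theorem in each half-space, some compactly supported diffeomorphism of $\R^6$ equals $F$ near $Z$ and $F'$ near $Z'$. The complement of $F(Z)\cup F'(Z')$ is connected, because this compact set has dimension at most $2$ \cite{HW}. Applying the disk theorem in this complement, we obtain a compactly supported diffeomorphism $f_0$ of $\R^6$ such that
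\[f_0=F\text{ near }Z,\qquad f_0=F'\text{ near }Z',\qquad f_0\circ o_i=o'_i,\qquad f_0\circ e'=e .\]
We fix a compact neighborhood $N\subset V^3\setminus A^3$ of $Z$, and put $N':=\tau F(N)$. We take $N$ so small that $f_0=F$ near $N$, $f_0=F'$ near $N'$, and $N\cup N'$ misses the four cubes $o_i(K)$ and $e'(K)$.

\paragraph{Passages.}
Let $I,O\subset2D$ be compact sets with $e(I\times\{0\})\subset N$, and let $\delta\ge0$ be small. A \emph{$\delta$-passage} is a segment $(z_n)_{a\le n\le b}$ of an $F$-orbit, with $-\infty\le a<b\le+\infty$, such that:
\begin{itemize}
\item $z_n\in N$ for $n<b$,
\item $z_a\in e(I\times2\delta D)$ if $a$ is finite,
\item $z_b\in\bigcup_io_i(2\delta D\times O)$ if $b$ is finite.
\end{itemize}
We will use the following compactness principle. Consider a sequence of passages, all defined at time $0$, whose data $(I,O,\delta)$ decrease to a limit. Then a subsequence converges, at each fixed time, to a passage for the limit data.

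\begin{lemm}\label{passages}
There are $\eta\in(0,1/10]$ and a compact neighborhood $O\subset D$ of $0$ such that, with $I:=\{1-\eta\le|x|\le1+\eta\}$ and for every small $\delta$:
\begin{itemize}
\item[$(i)$] $e(I\times2\delta D)\subset\inte N$ and $o_i(2\delta D\times O)\subset F(\inte N)$;
\item[$(ii)$] every $\delta$-passage satisfies $z_n\in\inte N$ for $n<b$, and its ends, when they exist, lie in $e(\inte I\times2\delta D)$ and in $\bigcup_io_i(2\delta D\times\inte O)$.
\end{itemize}
\end{lemm}

\begin{proof}
A full $F$-orbit in $N$ lies in $\Gamma^3$ by Property \ref{planar}(b). One of its coordinates is $p$, since otherwise it would converge to $A^3$. So it lies in $X$. It follows that, for the data $(S,\{0\},0)$, every passage satisfies $z_n\in Z\subset\inte N$ for $n<b$. By compactness, we can fix small neighborhoods $I_1$ of $S$ and $O_1$ of $0$ such that $(i)$ and the first assertion of $(ii)$ hold for the data $(I_1,O_1,0)$.

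Let us describe the ends of the passages for these data. As $F$ preserves the vertical foliation, the iterates of the disk $e(3D\times\{0\})$ are transverse to the exit disks. So there are only countably many finite passages, up to a shift of time.

By Property \ref{planar}(a), a passage with $a$ finite and $b=+\infty$ starts in $e(S\times\{0\})$. Hence $|x|$ takes only countably many values on the set of initial points. We choose $\eta$ so that $I\subset I_1$ and $1\pm\eta$ are not among these values.

By Property \ref{planar}(b), the terminal points of the passages with $a=-\infty$ form a compact subset of $(A\cup W^u(p))^3$. Now $A\cup W^u(p)$ meets a vertical segment in the union of a zero-dimensional compact set and a countable set. So the coordinates $y$ of all terminal points form a zero-dimensional set, which contains $0$. We choose a compact neighborhood $O\subset O_1$ of $0$ whose boundary misses this set.

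Then the Lemma holds for $\delta=0$, and by compactness for every small $\delta$.
\end{proof}

\subsection{Second step: the twisted connection}

For $\xi,y\in\R^3$, put
\[\varphi_0(\xi,y):=\xi,\qquad \varphi_1(\xi,y):=\frac{\xi-\sigma}{10},\qquad \varphi_2(\xi,y):=\frac y2+\frac{\xi-\sigma}{10}.\]
On $I\times I$ we have $|\varphi_1|\le0.21$, $0.24\le|\varphi_2|\le0.76$ and $|\varphi_0|\ge0.9$.

\begin{lemm}\label{untwist}
There is a diffeomorphism $\Psi$ of $\R^6$, supported in the interior of $2D\times2D$, such that
\[\Psi(\varphi_k(\xi,y),y)=(\xi,2^{-k}y)\qquad\text{for }(\xi,y)\in I\times I,\quad k=0,1,2.\]
\end{lemm}

\begin{proof}
Let $\theta^t$ be a flow supported in $\inte 2D$ and equal to $y\mapsto2^{-t}y$ for $|y|\le1.1$ and $t\ge0$. Let $t(x)$ be a smooth function, supported in $\{|x|<0.9\}$ and equal to $k$ on $\varphi_k(I\times I)$. The diffeomorphism $(x,y)\mapsto(x,\theta^{t(x)}(y))$ sends $(\varphi_k(\xi,y),y)$ to $(\varphi_k(\xi,y),2^{-k}y)$.

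The three shells $2^{-k}I$ are disjoint. For $k=1,2$ and $y$ close to $2^{-k}I$, the map $\varphi_k(\cdot,2^ky)$ is a homothety of positive ratio which sends the cube $1.1\,D$ into itself. The linear isotopy joins it to the identity through embeddings of this cube, smoothly in $y$. By isotopy extension and a cutoff in $y$, we get a diffeomorphism $(x,y)\mapsto(\Theta_y(x),y)$, supported in the interior of $2D\times 2D$, with $\Theta_y(\varphi_k(\xi,2^ky))=\xi$ for $\xi\in I$, $y\in2^{-k}I$ and $k=0,1,2$. We let $\Psi$ be the composition of the two diffeomorphisms.
\end{proof}

Let $\delta>0$ be small. We compose $(x,y)\mapsto(x/\delta,y)$, then $\Psi$ or the identity, then $(x,y)\mapsto(x,\delta y)$. This gives two orientation preserving embeddings of the cube $2\delta D\times2D$ into $\inte K$. By the disk theorem, they extend to diffeomorphisms of $K$ which are the identity near $\partial K$. We use them to modify $f_0$ inside the cubes $e'(K)$ and $o_i(K)$. The result is a compactly supported $C^\infty$ diffeomorphism $f=f_\delta$, equal to $F$ near $N$ and to $F'$ near $N'$, such that
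\begin{align}
f\big(o_i(\delta\xi,y)\big)&=o'_i(\xi,\delta y)&&\text{for }(\xi,y)\in O\times O,\ i=1,2,3,\label{t1}\\
f\big(e'(\delta\varphi_k(\xi,y),y)\big)&=e(\xi,2^{-k}\delta y)&&\text{for }(\xi,y)\in I\times I,\ k=0,1,2.\label{t2}
\end{align}
We call \emph{tubes} the six disjoint sets on which these formulas are given. Each tube is parametrized by $(\xi,y)$. Let $\mathcal N$ be the union of $N$, $N'$ and the tubes, and put $\Xi:=\bigcap_{n\in\Z}f^n(\mathcal N)$.

\subsection{Third step: the basic set}

By Lemma \ref{passages}$(i)$, $f$ sends the tubes into $N\cup N'$. Let us cut an orbit of $\Xi$ just after each of its visits to a tube. Each piece is either a $\delta$-passage, or becomes one after applying $\tau$ and reversing time.

\paragraph{Proof that $\Xi\subset\inte\mathcal N$.}
By Lemma \ref{passages}$(ii)$, a point of $\Xi$ which is not in a tube lies in the interior of $N\cup N'$. Consider a point of $\Xi$ in a tube, with parameters $(\xi,y)$. The same Lemma, applied to the piece which ends at this point, shows that $y$ is interior to $O$ or to $I$, according to the tube. Applied to the next piece, it shows the same for $\xi$. So the point is interior to the tube.

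\paragraph{Proof that no nonzero vector over $\Xi$ has a bounded orbit, for $\delta$ small.}
Otherwise, for a sequence $\delta\to0$, we have $Tf_\delta$-orbits $(v_n)$ over $\Xi$ with $\sup_n\|v_n\|=1$ and $\|v_0\|\ge1/2$. At a visit to a tube, both the vector and its image are bounded. So \eqref{t1} and \eqref{t2} show that its components $d\xi$ and $dy$ are bounded, uniformly in $\delta$. Hence the $x$-component of the vector is $O(\delta)$, and the $y$-component of its image is $O(\delta)$, in the corresponding charts.

Take a limit of the pieces which contain time $0$, using the symmetry $\tau$ if needed. We get a $0$-passage carrying a nonzero bounded orbit of $TF$. If $a$ is finite, the initial vector is tangent to $e(3D\times\{0\})$. If $b$ is finite, the terminal vector is vertical. There are three cases.
\begin{itemize}
\item If $a$ is finite, the initial vector is not vertical, and its component transverse to the vertical foliation is multiplied by $\mu$ at each step. So it can neither become vertical nor stay bounded forever.
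\item If $a=-\infty$ and $b$ is finite, the vectors are vertical and the backward orbit converges to $X$. So they are unbounded in the past.
\item If $a$ and $b$ are infinite, the passage lies in the hyperbolic set $X$, over which no nonzero orbit is bounded.
\end{itemize}
Each case is a contradiction.

\paragraph{Proof that the connections belong to one chain class.}
The set $X\cup\bigcup_{n\ge0}F^n(e(S\times\{0\}))$ is compact, forward invariant and contained in $\inte N$. All its orbits converge to $X$, so $TF$ contracts the vertical bundle uniformly over it. We now fix $\delta$ so small that the preceding statements hold, and that
\begin{equation}\label{contraction}
\begin{array}{c}
\text{the disks }F^n\big(e(\{\xi\}\times2\delta D)\big),\ n\ge0,\text{ stay in }N\\
\text{and shrink exponentially, uniformly in }\xi\in S.
\end{array}
\end{equation}
Put
\[C:=\{e'(\delta\varphi_k(\xi,y),y):\ \xi,y\in S,\ k=0,1,2\}.\]
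By \eqref{t2} and \eqref{contraction}, the forward orbit of such a point follows the $F$-orbit of $e(\xi,0)$ and converges to $X$. Its backward orbit is the image by $\tau$ of the forward $F$-orbit of $e(y,\delta\varphi_k(\xi,y))$, and converges to $\tau X$. In particular $C\subset\Xi$.

Take $\xi$ in an open face $\{|\xi_l|=1\}$ of $S$, and $y$ in an open face $\{|y_i|=1\}$. Then the orbit goes from $\tau X_i$ to $X_l$, and $i$ and $l$ are arbitrary. By \eqref{t1}, the orbit of $z^i$ lies in $\Xi$ and goes from $X_i$ to $\tau X_i$. So the six transitive sets $X_i$ and $\tau X_i$ lie in a single chain recurrence class $\Lambda$ of $f|\Xi$.

Every point of $X$ can be joined to some $X_i$ by pseudo-orbits in $X$ with arbitrarily small jumps. Indeed, we keep one coordinate equal to $p$, push into $\gamma$ the other coordinates equal to $p$, and iterate. Symmetrically, every point of $\tau X$ can be reached from some $\tau X_i$. Therefore $C\subset\Lambda$.

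\paragraph{Proof that $\Lambda$ is a basic set.}
The restriction of $f$ to the class $\Lambda$ is chain transitive \cite{Co}. By a theorem of Selgrade \cite{Se} (see also \cite{CFS}), a compact, invariant, chain transitive set over which no nonzero vector has a bounded orbit is hyperbolic. So $\Lambda$ is hyperbolic, and $u=3$ since it contains $X_1$.

If $z,z'\in\Lambda$ are close, the orbit of the point $W^s_\epsilon(z)\cap W^u_\epsilon(z')$ stays close to $\Lambda$. It lies in $\Xi$ because $\Xi\subset\inte\mathcal N$. It converges to $\Lambda$ in both time directions, so it lies in $\Lambda$. Thus $\Lambda$ has a local product structure and is locally maximal. By shadowing, it is transitive.

\paragraph{Conclusion.}
Let us check that
\[c:(x,y)\in D\times S\mapsto e'(\delta x,y)\]
is a twisted cube for $\Lambda$. We have $f^{-n}(c(x,y))=\tau F^n(e(y,\delta x))$, so \eqref{contraction} gives condition $(i)$ of Definition \ref{twisted}. Next,
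\[x=\varphi_0(x,y)\ \text{ for }x\in S,\qquad 0=\varphi_1(\sigma,y),\qquad y/2=\varphi_2(\sigma,y).\]
So the maps of condition $(ii)$ take their values in $C\subset\Lambda$. By \eqref{t2}, $f$ sends each of them continuously into a single disk $e(\{\xi\}\times2\delta D)$, which lies in a stable manifold by \eqref{contraction}. By Proposition \ref{obstruction}, no foliation extends the stable lamination of $\Lambda$.

In dimension $n>6$, we take the product of $f$ with $v\mapsto v/2$ on $\R^{n-6}$. Then $\Lambda\times\{0\}$ is a basic set with $u=3$ and the same twisted cube. By the disk theorem, this product agrees on a large ball with a compactly supported diffeomorphism of $\R^n$. The latter can be placed in a chart of any $n$-manifold.

Finally, Robinson \cite{Rs} proved that a $C^1$ diffeomorphism is structurally stable in a neighborhood of any basic set: there is a neighborhood $U$ of $\Lambda$ such that, for $g$ $C^1$ close to $f$, some embedding $\mathsf h:U\to M$ sends $\Lambda$ to its continuation and satisfies $\mathsf h\circ f=g\circ\mathsf h$ on $U\cap f^{-1}(U)$. For $k$ large, the backward iterates of $f^{-k}\circ c$ stay in a compact subset of $U$. The conditions of Definition \ref{twisted} are topological, so $\mathsf h\circ f^{-k}\circ c$ is a twisted cube for the continuation of $\Lambda$. Proposition \ref{obstruction} applies again, and Theorem \ref{main} is proved. \qed

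\begin{rema}\label{sharp}
In dimension $6$, the point $e(\sigma,0)$ lies on a stable manifold of $\Lambda$. Its preimage lies in $e'(K)$ and outside the tubes, hence outside $\mathcal N$. So $\Lambda$ is not a repeller, and its stable slices have dimension at most $2$. Thus the bound $1$ on the slices in Theorem \ref{positive} cannot be replaced by $2$.
\end{rema}

\end{document}
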